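\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Stable laws for the mass, and Gumbel fluctuations for the peaks,
of the parabolic Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{stat}{Statement}[section]
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic heat equation on the line with linear multiplicative
white noise and flat initial data. For every $\rho>0$ we find the limit law of
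its mass in a window of length $\e^{\rho t}$. That law is stable of index
$(12\rho)^{1/3}$ when $\rho<2/3$, and Gaussian otherwise. When $\rho<1/12$
the mass sits on a few islands of length $O(\log t)$ and has
Poisson--Dirichlet statistics. We also prove that the spatial maximum of the
KPZ equation has Gumbel fluctuations, both at fixed and at growing times.
The proofs rest on a correlation-length bound that is uniform in the order of
the moment.\\

\noindent{\it Keywords:} Parabolic Anderson model, KPZ equation, stable laws,
extreme values, correlation length.\\

\noindent{\it AMS 2020 subject classification:}
Primary 60H15; Secondary 60F05, 60G70.
\end{abstract}

\section{Introduction}

Our subject is the parabolic Anderson model
\begin{equation}\label{heat}
	\frac{\partial}{\partial t}u_t(x)=\frac12\frac{\partial^2}{\partial x^2}u_t(x)
	+u_t(x)\dot W_t(x)\qquad(t>0,\ x\in\R),
\end{equation}
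in which $\dot W$ is a space-time white noise and $u_0\equiv1$. There is a
unique continuous mild solution \cite{Walsh}. It is strictly positive
\cite{Mueller}, is stationary in $x$, and has mean one. Its logarithm is the
Hopf--Cole solution of the KPZ equation. We seek limit laws for the mass
$\int_0^Ru_t(x)\,\d x$ and the maximum $\max_{[0,R]}u_t$ when these are
governed by a few very tall peaks.

For $k,t>0$ and $R>1$ put
\begin{equation}
	\lambda(k):=\frac{k^2-1}{24},\qquad
	\beta(k):=\frac{3k^2-1}{24},\qquad
	\alpha:=\left(\frac{12\log R}{t}\right)^{1/3}.
\end{equation}
The $k$th moment of $u_t(0)$ is $\exp\{tk\lambda(k)+o(t)\}$ \cite{DT,GL}.
Informally, it comes from peaks of height $\e^{t\beta(k)}$, whose density is
$\e^{-tk^3/12}$. Thus $\alpha$ is the order of the moment that
corresponds to the tallest peaks in $[0\,,R]$.

When $t$ is fixed and $R\to\infty$, the mass satisfies a central limit
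theorem \cite{HNV}. The problem changes when $R=\e^{\rho t}$, the range in
which quenched behavior gives way to annealed behavior \cite{BMR}. Stable
laws are known to appear in this range for sums of independent random
exponentials \cite{BBM,BKL}, and for the lattice Anderson model with certain
time-independent potentials \cite{GSch}. Noise that is white in time was
treated by Cranston and Molchanov \cite{CM} on the lattice, and by Kim and Yi
\cite{KY} for \eqref{heat} and its nonlinear versions. These authors prove a
law of large numbers and a central limit theorem when $\rho$ exceeds
thresholds that are given by moment Lyapunov exponents. Kim and Yi show in
addition that the central limit theorem fails for small $\rho$. As far as we
know, the limit law below the Gaussian threshold has not been found for
either model. Our first theorem finds it for \eqref{heat}.

For $0<\alpha<2$, let $S_\alpha$ be the stable L\'evy process with
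\begin{equation}\label{stable}
	\E\,\e^{i\theta S_\alpha(\tau)}=\exp\left(\tau\int_0^\infty
	\left[\e^{i\theta y}-1-i\theta\chi(y)\right]\frac{\alpha\,\d y}{y^{1+\alpha}}\right),
\end{equation}
where $\chi(y)$ is $0$, $\sin y$, or $y$, according as $\alpha<1$, $\alpha=1$,
or $\alpha>1$. For $\alpha\ge2$, let $S_\alpha$ be standard Brownian motion.

\begin{theorem}\label{th:stable}
	Let $\rho>0$ and $R:=\e^{\rho t}$, so that $\alpha=(12\rho)^{1/3}$.
	There are nonrandom $a_t>0$ and $b_t\in\R$ such that, as $t\to\infty$,
	\begin{equation}
		\left\{\frac{1}{a_t}\left(\int_0^{\tau R}u_t(x)\,\d x-\tau b_t\right)
		\right\}_{\tau\in[0,1]}\longrightarrow\{S_\alpha(\tau)\}_{\tau\in[0,1]}
	\end{equation}
	in finite-dimensional distributions. Here $b_t=0$ if $\rho<1/12$,
	and $b_t=R$ if $\rho>1/12$. If $\rho\le2/3$, then
	$\log a_t=t\beta(\alpha)+O(\log t)$.
\end{theorem}

By convergence of types, a nondegenerate Gaussian limit is therefore possible
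if and only if $\rho\ge2/3$. The range $\rho>2/3$ is that of the usual central
limit theorem, and is included for completeness. When $\rho<1/12$ we can
also say where the mass is.

\begin{theorem}\label{th:islands}
	Let $0<\rho<1/12$ and $R:=\e^{\rho t}$.
	\begin{enumerate}
	\item The probability measure on $[0\,,1]$ whose density is proportional to
		$\tau\mapsto u_t(\tau R)$ converges in law, for the weak topology, to
		$\sum_iw_i\delta_{\tau_i}$. Here $(w_i)$ has the Poisson--Dirichlet law
		with parameters $(\alpha\,,0)$, and the $\tau_i$ are i.i.d.\ uniform and
		independent of $(w_i)$.
	\item There is $K=K(\rho)$ with the following property. For each $\epsilon>0$
		there is $n$ such that, for all large $t$, with probability at least
		$1-\epsilon$, some $n$ intervals of length $K\log t$ carry a fraction at least
		$1-\epsilon$ of $\int_0^Ru_t(x)\,\d x$.
	\end{enumerate}
\end{theorem}

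We turn to the maximum. For fixed $t$, Conus, Joseph, and Khoshnevisan
\cite{CJKchaos} showed that $\max_{[0,R]}\log u_t$ has order $(\log R)^{2/3}$.
X.~Chen \cite{Chen} found the constant $\frac34(2t/3)^{1/3}$, and Pu \cite{Pu}
has recently obtained the corresponding first-order result for the minimum.
We know of no earlier result on the fluctuations of the maximum.

Fix $\kappa\in(0\,,1/2)$, as small as we like, and call $(t\,,R)$
\emph{admissible} if $t\ge\kappa$ and $\alpha\ge2\kappa$. This covers fixed
times, the times $t=\rho^{-1}\log R$, and all times in between.

\begin{theorem}\label{th:gumbel}
	There are nonrandom numbers $m=m(t\,,R)=t\beta(\alpha)+O(\log\log R)$ such that,
	for all disjoint closed intervals $T_1,\ldots,T_n\subset[0\,,1]$ and all
	$x_1,\ldots,x_n\in\R$,
	\begin{equation}
		\P\left\{\max_{RT_j}\log u_t\le m+\frac{x_j}{\alpha}\ \text{ for all }j\right\}
		\longrightarrow\prod_{j=1}^n\exp\left(-|T_j|\e^{-x_j}\right)
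	\end{equation}
	as $R\to\infty$, uniformly over admissible $(t\,,R)$.
\end{theorem}

\begin{remark}\begin{enumerate}
	\item At a fixed time, the maximum of the KPZ equation over $[0\,,R]$ thus
		fluctuates on the vanishing scale $(t/12)^{1/3}(\log R)^{-1/3}$.
	\item The theorems extend to the noise term $qu\dot W$, since the solution
		then has the law of $u_{q^4t}(q^2x)$.
	\item Our $m$, and $a_t$ when $\rho<2/3$, are defined through quantiles.
		We locate them only to the accuracy stated above.\qed
\end{enumerate}\end{remark}

All three theorems come from an idea of Conus, Joseph, and Khoshnevisan
\cite{CJK}. They study the peaks of $u_t$ through its \emph{correlation length}:
the solution is coupled with a field that uses only nearby noise, so that
distant peaks become independent trials. Their coupling is made at a fixed
time, and needs a lag of order $k^3$ to control $k$th moments. We measure
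the error of the coupling relative to the same moment of $u_t$. A lag of order
$\sqrt t$ then suffices, for all $k$ and $t$ at once.

For a bounded interval $A$, let $\Phi_A$ denote either the norm of $L^1(A)$ or
the norm of $L^\infty(A)$. Statements about $\Phi$ hold for both choices.

\begin{theorem}\label{th:main}
	For each $t>0$ there are measurable random fields $u^I_t$, indexed by the
	bounded open intervals $I$, with the following properties.
	\begin{enumerate}
	\item If $I\subset J$, then a.s.\ $0\le u^I_t\le u^J_t\le u_t$ almost everywhere.
	\item $u^I_t$ is a function of the noise in $[0\,,t]\times I$, and the
		construction commutes with spatial translations.
	\item There is a centered Gaussian variable $G$, of variance $t/|I|$,
		that is independent of the field $\e^{-G}u^I_t$.
	\item If $k\ge\kappa$, $b\ge1$, and $\text{\rm dist}(A\,,I^c)\ge b\sqrt t$, then
		\begin{equation}\label{CL}
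			\left\|\Phi_A(u_t-u^I_t)\right\|_k\le C\e^{-b^2/98}\left\|\Phi_A(u_t)\right\|_k,
		\end{equation}
		where $\|X\|_k:=(\E|X|^k)^{1/k}$ and $C$ depends only on $\kappa$.
	\end{enumerate}
\end{theorem}

Independence reduces our theorems to the tail of one block. What is needed
is the \emph{ratio} of that tail at two nearby levels. The upper-tail estimates
for flat data in \cite{GH,GL} do not give this, since their errors in the
logarithm of the tail are unbounded. However, \eqref{CL} allows strips so narrow
that the Gaussian factor in part 3 smooths the tail on the required scale.
To state the result, let
\begin{equation}\label{scales}
	N:=\log R,\qquad\Lambda:=\log N,\qquad d:=\lceil\Lambda\sqrt t\,\rceil,\qquad
	\ell:=(4\lceil\Lambda\rceil+2)d.
\end{equation}

\begin{theorem}\label{th:tail}
	Let $X:=\Phi_{[d,\ell-d]}(u_t^{(0,\ell)})$. For admissible $(t\,,R)$ with $R$
	large, there is $m=t\beta(\alpha)+O(\Lambda)$ such that
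	\begin{equation}\label{tail}
		\e^{-\alpha x-C\alpha|x|/\Lambda}\le
		\frac R\ell\,\P\{\log X>m+x\}\le\e^{-\alpha x+C\alpha|x|/\Lambda}.
	\end{equation}
	The lower bound holds for $|x|\le\Lambda^2$, and the upper bound for all $x\in\R$.
\end{theorem}

\noindent\textbf{Open Problem.} Does an analogue of Theorem \ref{th:stable}
hold for the lattice model of \cite{CM}? Our proof uses shear invariance and an
exact formula, and that model has neither.\\

We write $p_t(x):=(2\pi t)^{-1/2}\e^{-x^2/(2t)}$. The letters $c$ and $C$ denote
positive constants that may change from line to line. They depend only on
$\kappa$, and also on $\rho$ in Sections \ref{sec:stable} and \ref{sec:islands}.
We often use the subadditivity of $\|\cdot\|_k^\kappa$ for $k\ge\kappa$.
The noise is taken to be defined at negative times too.

Theorems \ref{th:main} and \ref{th:tail} are established first, in
Sections \ref{sec:main} and \ref{sec:tail}. Theorems \ref{th:stable},
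\ref{th:islands}, and \ref{th:gumbel} are derived from them in
Sections \ref{sec:stable}, \ref{sec:islands}, and \ref{sec:gumbel}.

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We use the Feynman--Kac approximation of Bertini and Cancrini \cite{BC}.
Fix $t>0$. Under $\bE_x$, let $B$ be a Brownian motion that starts at $x$ and is
independent of the noise. Let $\varphi$ be a smooth even probability density
supported in $[-1\,,1]$, put $\varphi_\epsilon:=\epsilon^{-1}\varphi(\cdot/\epsilon)$,
and define
\begin{equation}
	\mathcal E_\epsilon:=\exp\left(\int_{(0,t)\times\R}\varphi_\epsilon(y-B_{t-r})\,
	W(\d r\,\d y)-\frac t2\int_\R\varphi_\epsilon^2\right).
\end{equation}
If $F=F(B)$ is square integrable and $B'$ is an independent copy of $B$, then
\[
	\E\left[\bE_x(F\mathcal E_\epsilon)\,\bE_x(F\mathcal E_{\epsilon'})\right]
	=\bE_x\left[F(B)F(B')\exp\int_0^t(\varphi_\epsilon*\varphi_{\epsilon'})(B_r-B'_r)\,\d r\right].
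\]
The last integral tends to the local time of $B-B'$ at zero as
$\epsilon,\epsilon'\downarrow0$. It is at most the maximal local time, which has
all exponential moments. Hence
\begin{equation}\label{L2}
	\sup_{\epsilon>0}\|\bE_x(F\mathcal E_\epsilon)\|_2\le
	\text{const}(t)\cdot(\bE_xF^2)^{1/2},
\end{equation}
and $u_t[F](x):=\lim_{\epsilon\downarrow0}\bE_x(F\mathcal E_\epsilon)$ exists in
$L^2(\P)$. The map $F\mapsto u_t[F](x)$ is linear, positive, and continuous
in $L^2$. Moreover, $u_t[1]=u_t$ \cite{BC}.

We take jointly measurable versions of these fields. By Fubini's theorem, an
inequality that holds a.s.\ at each $x$ then holds a.s.\ almost everywhere,
which is all that $\Phi_A$ requires. For $0<s\le t$, define
\begin{equation}
	u_t^{I,s}:=u_t\left[\1\{B_r\in I\text{ for all }r\le s\}\right]
	\quad\text{and}\quad u^I_t:=u^{I,t}_t.
\end{equation}

\begin{lemma}\label{lem:shear}
	If $k\ge\kappa$, $b\ge1$, $0<s\le t$, and $\text{\rm dist}(A\,,I^c)\ge b\sqrt s$, then
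	\[
		\|\Phi_A(u_t-u_t^{I,s})\|_k\le C\e^{-b^2/98}\|\Phi_A(u_t)\|_k.
	\]
\end{lemma}

\begin{proof}
	We use the well-known invariance of white noise under shears.
	For $0\le r<r'\le t$ and $\theta\in\R$, let
	\[
		F_\theta:=\exp\left\{\theta(B_{r'}-B_r)-\tfrac12\theta^2(r'-r)\right\}.
	\]
	By the Cameron--Martin theorem, weighting by $F_\theta$ adds to $B$ the
	nonrandom function $g(v):=\theta\,|[0\,,v]\cap[r\,,r']|$, whatever the starting
	point. Thus $u_t[F_\theta]$ is the field $u_t$ computed from the noise
	$\dot W_v(y+g(t-v))$. This is again a white noise, so $u_t[F_\theta]$ has the
	same law as $u_t$, as a field. We note also that for $z>0$ and $\theta:=z/(r'-r)$,
	\begin{equation}\label{cheb}
		\1\{|B_{r'}-B_r|>z\}\le\e^{-z^2/(2(r'-r))}(F_\theta+F_{-\theta}).
	\end{equation}

	Suppose that $B$ starts in $A$ and leaves $I$ by time $s$. Because
	$\sum_{n\ge0}2^{-n/4}<7$, there are $n\ge0$ and $0\le j<2^n$ for which
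	\[
		\left|B_{(j+1)s2^{-n}}-B_{js2^{-n}}\right|>\tfrac17\,b\sqrt s\,2^{-n/4}.
	\]
	Apply \eqref{cheb} to each of these events. We obtain, a.e.\ on $A$,
	\[
		0\le u_t-u_t^{I,s}\le\sum_{n=0}^\infty\e^{-b^22^{n/2}/98}
		\sum_{i=1}^{2^{n+1}}u^{(n,i)},
	\]
	where each field $u^{(n,i)}$ has the law of $u_t$. [To justify the infinite sum,
	take finite unions of the events first and use \eqref{L2}.] The lemma follows
	from subadditivity, since
	$\sum_n2^{n+1}\e^{-\kappa b^22^{n/2}/98}\le C\e^{-\kappa b^2/98}$ for $b\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
	Part 1 holds because $F\mapsto u_t[F]$ is positive, and part 4 is
	Lemma \ref{lem:shear} with $s=t$.

	Let $F^\epsilon$ be the indicator that $B$ stays at distance more than
	$\epsilon$ from $I^c$ up to time $t$. By \eqref{L2}, $u_t^I(x)$ is the
	$L^2(\P)$-limit of $\bE_x(F^\epsilon\mathcal E_\epsilon)$. The latter involves
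	only the noise in $[0\,,t]\times I$, which proves part 2.

	For part 3, put
	\[
		G:=\frac{W([0\,,t]\times I)}{|I|},\qquad
		W'(\d r\,\d y):=W(\d r\,\d y)-\frac Gt\,\1_{[0,t]\times I}(r\,,y)\,\d r\,\d y.
	\]
	Then $G$ has variance $t/|I|$. It is uncorrelated with $W'$, and hence
	independent of $W'$. When $F^\epsilon=1$, the Wiener integral in
	$\mathcal E_\epsilon$ equals $G$ plus the same integral against $W'$. Therefore
	$\e^{-G}\bE_x(F^\epsilon\mathcal E_\epsilon)$ is a function of $W'$, and so is
	its limit in probability.
\end{proof}

\section{Proof of Theorem \ref{th:tail}}\label{sec:tail}

We first determine the tail of $X$ up to polynomial factors. This requires
three known facts.

\begin{description}
\item[Fact 1] \cite{AJRS,AKQ}. Equation \eqref{heat} has a continuous, strictly
	positive Green function $Z(s,x;t,y)$, defined for $s<t$, with
	$u_t(y)=\int Z(0,x;t,y)\,\d x$. It satisfies the Chapman--Kolmogorov equation,
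	and $Z(s,\cdot\,;t,\cdot)$ is a function of the noise in $[s\,,t]\times\R$.
	The ratio $\cZ(s,x;t,y):=Z(s,x;t,y)/p_{t-s}(y-x)$ has mean one. Its law as a
	field in $(x\,,y)$ depends only on $t-s$, and is invariant under all
	translations of $\R^2$. The supremum of $\cZ(0,\cdot\,;1,\cdot)$ over $[0\,,1]^2$
	has all moments.
\item[Fact 2.] Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy point process,
	and let $\xi_1,\xi_2,\ldots$ be i.i.d.\ mean-one exponential variables that are
	independent of it. For every $s>0$,
	\begin{equation}\label{airy}
		Z(0,0;s,0)\ \text{ has the law of }\
		\e^{-s/24}\sum_{i\ge1}\xi_i\exp\left\{(s/2)^{1/3}\mathfrak a_i\right\}.
	\end{equation}
	The equality of the two Laplace transforms is the formula of Amir, Corwin, and
	Quastel \cite{ACQ}, in the form given by Borodin and Gorin \cite{BG}. The
	reading \eqref{airy} is due to Gorin and Sodin \cite{GSod}.
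\item[Fact 3] \cite{BG,TW}. The Airy point process is determinantal with a
	positive semidefinite kernel. For $\theta>0$, and as $x\to\infty$,
	\begin{equation}\label{TW}
		\E\sum_i\e^{\theta\mathfrak a_i}=\frac{\e^{\theta^3/12}}{2\sqrt{\pi\theta^3}},
		\qquad
		\P\{\mathfrak a_1>x\}\sim\frac{\e^{-4x^{3/2}/3}}{16\pi x^{3/2}}.
	\end{equation}
\end{description}

We abbreviate $\cZ_s:=\cZ(0,0;s,0)$.

\begin{lemma}\label{lem:Z}
	$\|\cZ_s\|_k\le(2+k+s)^C\e^{s\lambda(k)}$ for all $k\ge\kappa$ and $s>0$.
\end{lemma}

\begin{proof}
	Let $x_i:=(s/2)^{1/3}\mathfrak a_i$ and $\Sigma:=\sum_i\xi_i\e^{x_i}$. Then
	$\cZ_s$ has the law of $\sqrt{2\pi s}\,\e^{-s/24}\Sigma$, and
	\begin{equation}\label{lap}
		\E\sum_i\e^{\theta x_i}=(2\pi s\theta^3)^{-1/2}\e^{s\theta^3/24}\qquad(\theta>0).
	\end{equation}
	Suppose that $k\le1$. If $s\le1$, then $\|\cZ_s\|_k\le1$ suffices. If $s>1$,
	use \eqref{lap} and $\Sigma^k\le\sum_i\xi_i^k\e^{kx_i}$.

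	Now let $k>1$. For $j\in\Z$, let $n_j$ be the number of $x_i$ in $[j\,,j+1)$,
	and let $\mu_j:=\E n_j$. By Hadamard's inequality the $r$th factorial moment of
	$n_j$ is at most $\mu_j^r$. Hence $\E n_j^r\le r^r\max(\mu_j\,,\mu_j^r)$ for all
	integers $r\ge1$. Take $r=\lceil k\rceil$, and use $n_j^k\le n_j^r$ if $\mu_j\le1$
	and $\|n_j\|_k\le\|n_j\|_r$ otherwise. This gives
	$\|n_j\|_k\le4k^2(\mu_j+\mu_j^{1/k})$. Since $\|\xi_1\|_k\le k$, Minkowski's
	inequality yields
	\[
		\|\Sigma\|_k\le Ck^3\sum_{j\in\Z}\e^j\left(\mu_j+\mu_j^{1/k}\right).
	\]
	By \eqref{lap}, $\sum_j\e^j\mu_j\le(2\pi s)^{-1/2}\e^{s/24}$. For the other sum,
	put $\delta:=1/(2k(1+s))$ and apply $\mu_j\le\e^{-\theta j}\,\E\sum_i\e^{\theta x_i}$
	with $\theta:=k+\delta\,\text{sgn}(j)$. Because $\theta\ge1/2$ and
	$s\theta^3/k\le sk^2+4$, we get
	\[
		\e^j\mu_j^{1/k}\le C(1+s^{-1/2})\,\e^{-\delta|j|/k}\,\e^{sk^2/24}.
	\]
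	Summing over $j$ costs a factor $Ck/\delta$. Multiplication by
	$\sqrt{2\pi s}\,\e^{-s/24}$ finishes the proof.
\end{proof}

In the next two lemmas, $D:=2+k+t$.

\begin{lemma}\label{lem:upper}
	$\|\sup_{[0,1]}u_t\|_k\le D^C\e^{t\lambda(k)}$ for all $k\ge\kappa$ and $t>0$.
\end{lemma}

\begin{proof}
	First let $k\ge4$. By Minkowski's inequality,
	$\|u_s(y)\|_k\le\|\cZ_s\|_k\le D^C\e^{t\lambda(k)}$ for $s\le t$. We apply the
	Burkholder--Davis--Gundy inequality, whose constant is at most $2\sqrt k$
	\cite[Theorem B.1]{Kh}, to the mild form of \eqref{heat}. Since
	$\int_0^\infty\!\int_\R[p_s(x)-p_s(x-h)]^2\,\d x\,\d s=|h|$, it gives
	\[
		\|u_t(y)-u_t(y')\|_k\le D^C\e^{t\lambda(k)}|y-y'|^{1/2}.
	\]
	Dyadic chaining proves the claim, because
	$\sum_n2^{n/k-n/2}\le\sum_n2^{-n/4}$. The case $k=4$ also covers $k<4$ and $t\le2$.

	It remains to treat $k<4$ and $t>2$. For $i,j\in\Z$ let
	\[
		A_{ij}:=\int_i^{i+1}\!\!\int_j^{j+1}\cZ(0,x;t-1,y)\,\d y\,\d x,\qquad
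		Q_j:=\sup_{\substack{y\in[j,j+1]\\z\in[0,1]}}\cZ(t-1,y;t,z).
	\]
	By Fact 1, $A_{ij}$ has the law of $A_{00}$ and is independent of $Q_j$. Also,
	$\|Q_j\|_4\le C$ and
	\begin{equation}\label{cells}
		\sup_{[0,1]}u_t\le C\sum_{i,j}\e^{-(i-j)^2/(4t)}\e^{-j^2/4}A_{ij}Q_j.
	\end{equation}
	Chapman--Kolmogorov gives $Z(-1,0;t,0)\ge\eta\,p_{t-1}(1)A_{00}$, where
	\[
		\eta:=\inf_{x\in[0,1]}Z(-1,0;0,x)\cdot\inf_{y\in[0,1]}Z(t-1,y;t,0).
	\]
	The variable $\eta$ is positive and independent of $A_{00}$, and its law does not
	depend on $t$. Hence $\|A_{00}\|_k\le C\|\cZ_{t+1}\|_k$. Now use
	Lemma \ref{lem:Z} and subadditivity in \eqref{cells}.
\end{proof}

From here on $M_j:=\int_j^{j+1}u_t(x)\,\d x$. We record the identity
\begin{equation}\label{legendre}
	k\lambda(k)-k\beta(k)=-k^3/12,\quad\text{which gives}\quad
	\e^{t\lambda(\alpha)}=R^{-1/\alpha}\e^{t\beta(\alpha)}.
\end{equation}

\begin{lemma}\label{lem:lower}
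	There is $C_0=C_0(\kappa)$ such that for all $k,t\ge\kappa$,
	\[
		\P\left\{M_0\ge D^{-C_0}\e^{t\beta(k)}\right\}\ge D^{-C_0k}\e^{-tk^3/12}.
	\]
\end{lemma}

\begin{proof}
	Put $z:=\e^{t\beta(k)}$, $\delta:=D^{-2}$, and $V:=Z(-\delta,0;t+\delta,0)$.
	With $s=t+2\delta$, the right side of \eqref{airy} is at least $z$ as soon as
	$\xi_1\ge2$ and $(t/2)^{1/3}\mathfrak a_1\ge tk^2/8$. Therefore, by \eqref{TW},
	\begin{equation}\label{V:lower}
		\P\{V\ge z\}\ge D^{-C_1k}\e^{-tk^3/12}.
	\end{equation}

	Let $r:=\max(2k\,,1)$, so that $2k\le r\le k/\kappa$. Let $\mathcal G$ be generated
	by the noise in $[0\,,t]\times\R$. Split $V$ at times $0$ and $t$ and apply
	Minkowski's inequality conditionally. This gives
	\[
		\E(V^r\mid\mathcal G)^{1/r}\le\|\cZ_\delta\|_r^2\iint
		p_\delta(x)Z(0,x;t,y)p_\delta(y)\,\d x\,\d y\le D^CM^*,
	\]
	where $M^*:=\sup_j\e^{-|j|}M_j$. We have used Lemma \ref{lem:Z}, together with
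	the bound $p_\delta\le CD\e^{-2|j|}$ on $[j\,,j+1]$. Consequently, for
	$\epsilon\in(0\,,1)$,
	\[
		\P\{V\ge z\,,M^*\le\epsilon z\}\le D^{Cr}\epsilon^{r-k}z^{-k}\,\E(M^*)^k
		\le D^{Ck}\epsilon^kz^{-k}\,\E M_0^k.
	\]
	With $J:=\lceil2\log(1/\epsilon)\rceil$, stationarity and Markov's inequality give
	\[
		\P\{M^*>\epsilon z\}\le(2J+1)\P\{M_0>\epsilon z\}
		+\sum_{|j|>J}\e^{-k|j|}(\epsilon z)^{-k}\,\E M_0^k.
	\]
	The last sum is at most $C\epsilon^kz^{-k}\,\E M_0^k$. By Lemma \ref{lem:upper} and
	\eqref{legendre}, $z^{-k}\,\E M_0^k\le D^{Ck}\e^{-tk^3/12}$. Altogether,
	\[
		\P\{V\ge z\}\le(2J+1)\P\{M_0>\epsilon z\}+(D^{C_2}\epsilon)^k\e^{-tk^3/12}.
	\]
	For $\epsilon:=D^{-C_1-C_2-1/\kappa}$, the final term is at most half of the
	right side of \eqref{V:lower}. The lemma follows.
\end{proof}

In the rest of the paper $(t\,,R)$ is admissible and $R$ is large. Because
$N=t\alpha^3/12$, we have
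\begin{equation}\label{sizes}
	t\le CN,\qquad\alpha\le CN^{1/3},\qquad\alpha\sqrt t\ge cN^{1/3},\qquad
	\ell\le C\Lambda^2\sqrt t\le N.
\end{equation}
In particular, $D\le N^2$ when $k\le N$. Theorem \ref{th:main} and
Lemma \ref{lem:upper} therefore imply that
\begin{equation}\label{error}
	\left\|\Phi_A(u_t-u_t^I)\right\|_k\le\e^{t\lambda(k)-b^2/99}
\end{equation}
whenever $|A|=1$, $\kappa\le k\le N$, $b\ge\Lambda$, and
$\text{dist}(A\,,I^c)\ge b\sqrt t$.

\begin{proof}[Proof of Theorem \ref{th:tail}]
	Define $\psi(x):=\log\P\{\log X>t\beta(\alpha)+x\}$. By Lemma \ref{lem:upper},
	$\|X\|_\alpha\le N^C\e^{t\lambda(\alpha)}$. Markov's inequality and
	\eqref{legendre} give
	\begin{equation}\label{psi:up}
		\psi(x)\le-N-\alpha x+C\alpha\Lambda\qquad(x\in\R).
	\end{equation}

	Next let $|x|\le3\Lambda^2$ and $y:=x+(2C_0+1)\Lambda$. Define $k>0$ by
	$t\beta(k)=t\beta(\alpha)+y$, that is, $k^2=\alpha^2+8y/t$. By \eqref{sizes},
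	$k/\alpha\to1$ uniformly, and
	\[
		\frac{tk^3}{12}=N+\alpha y+O\left(\frac{y^2}{t\alpha}\right)=N+\alpha y+o(1).
	\]
	Take $A:=[d\,,d+1]$. Since $\Phi_A(u_t)\ge M_d$, Lemma \ref{lem:lower} shows that
	\[
		\P\left\{\Phi_A(u_t)\ge2\e^{t\beta(\alpha)+x}\right\}\ge\e^{-N-\alpha x-C\alpha\Lambda}.
	\]
	On the other hand, \eqref{error} for the moment of order $\alpha$ shows that
	\[
		\P\left\{\Phi_A(u_t-u_t^{(0,\ell)})\ge\e^{t\beta(\alpha)+x}\right\}
		\le\e^{-N-\alpha x-\alpha\Lambda^2/99}.
	\]
	If the first event occurs and the second does not, then
	$\log X>t\beta(\alpha)+x$. Together with \eqref{psi:up}, this proves that
	\begin{equation}\label{psi:rough}
		|\psi(x)+N+\alpha x|\le C\alpha\Lambda\qquad(|x|\le3\Lambda^2).
	\end{equation}

	We now pass from $\psi$ to its derivative. The tool is the classical fact that
	a Gaussian convolution is log-semiconvex; see Eldan and Lee \cite{EL} for another
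	application of it to tails. By part 3 of Theorem \ref{th:main} and the
	homogeneity of $\Phi$, we can write $\log X=G+H$. Here $H\in[-\infty\,,\infty)$ is
	independent of $G$, and $G$ has variance $v:=t/\ell$. Thus
	\[
		\e^{\psi(x)+x^2/(2v)}=\int_{-\infty}^\infty\e^{xz/v}\,p_v(z)\,
		\P\{H>t\beta(\alpha)+z\}\,\d z.
	\]
	The right side is the Laplace transform of a positive measure. Hence
	$\psi(x)+x^2/(2v)$ is smooth and convex, which means that
	\[
		\psi(x+h)\ge\psi(x)+h\psi'(x)-\frac{h^2}{2v}\qquad(x,h\in\R).
	\]
	Choose $h=\pm\Lambda^2$ and insert \eqref{psi:rough}. For $|x|\le2\Lambda^2$ we
	find, using \eqref{sizes}, that
	\begin{equation}\label{psi:fine}
		|\psi'(x)+\alpha|\le\frac{C\alpha}{\Lambda}+\frac{\Lambda^2\ell}{2t}
		\le C\alpha\left(\frac1\Lambda+\frac{\Lambda^4}{\alpha\sqrt t}\right)
		\le\frac{C\alpha}{\Lambda}.
	\end{equation}

	By \eqref{psi:rough}, there is $x_0=O(\Lambda)$ with $\psi(x_0)=\log(\ell/R)$.
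	Set $m:=t\beta(\alpha)+x_0$. For $|x|\le\Lambda^2$, both bounds in \eqref{tail}
	follow by integrating \eqref{psi:fine} from $x_0$ to $x_0+x$. For $|x|>\Lambda^2$,
	the upper bound follows from \eqref{psi:up}, because then $\Lambda\le|x|/\Lambda$.
\end{proof}

\section{Proof of Theorem \ref{th:stable}}\label{sec:stable}

We begin with a decomposition into long and short blocks, in the manner of
Bernstein, which is used in the next two sections as well. For $i\in\Z$ let
\begin{align*}
	A_i&:=[i\ell+d\,,(i+1)\ell-d],& I_i&:=(i\ell\,,(i+1)\ell),\\
	A_i'&:=[i\ell-d\,,i\ell+d],& I_i'&:=(i\ell-2d\,,i\ell+2d).
\end{align*}
The intervals $A_i$ and $A_i'$ tile the line. Let $U$ equal $u_t^{I_i}$ on $A_i$
and $u_t^{I_i'}$ on $A_i'$, and put
\[
	X_i:=\Phi_{A_i}(U),\qquad Y_i:=\Phi_{A_i'}(U).
\]
By Theorem \ref{th:main}, the $X_i$ are independent copies of $X$, and the $Y_i$
are i.i.d. The bound \eqref{error}, with $b=\Lambda$, applies to $u_t-U$ on
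each cell $[j\,,j+1]$, $j\in\Z$.

The interval $A_0$ contains $\lceil\Lambda\rceil$ disjoint translates of $I_0'$.
By monotonicity, $X_0$ dominates the maximum of $\lceil\Lambda\rceil$ independent
copies of $Y_0$. It follows that $\P\{Y_0>z\}\le\P\{X>z\}$ for all $z$, and that
\begin{equation}\label{seam}
	\P\{Y_0>z\}\le\frac2\Lambda\,\P\{X>z\}\qquad\text{whenever }\P\{X>z\}\le\tfrac12.
\end{equation}

For the remainder of this section and the next, $\Phi$ is the $L^1$ norm,
$R=\e^{\rho t}$, and $\kappa\le\alpha/2$. Thus $\alpha$ is constant and
$\Lambda=\log t+O(1)$. Let $a:=\e^m$, with $m$ from Theorem \ref{th:tail}, and let
$n:=R/\ell$. By \eqref{legendre},
\begin{equation}\label{a}
	t^{-C}a\le R^{1/\alpha}\e^{t\lambda(\alpha)}\le t^Ca.
\end{equation}
For $\tau\in[0\,,1]$ we have
\begin{equation}\label{decomp}
	\int_{-d}^{\lfloor\tau n\rfloor\ell-d}u_t(x)\,\d x
	=\sum_{0\le i<\lfloor\tau n\rfloor}X_i+\sum_{0\le i<\lfloor\tau n\rfloor}Y_i+\Delta_\tau,
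\end{equation}
where $\Delta_\tau$ is the integral of $u_t-U$ over the same interval.

\begin{lemma}\label{lem:Delta}
	For $\kappa\le k\le2$ and all large $t$,
	\[
		\left\|\Delta_\tau-\1_{\{k>1\}}\E\Delta_\tau\right\|_k\le
		R^{1/k}\e^{t\lambda(k)-\Lambda^2/100}.
	\]
\end{lemma}

\begin{proof}
	The variable $\Delta_\tau$ is a sum over at most $R$ unit cells. For $k\le1$, the
	claim follows from \eqref{error} and the subadditivity of $x\mapsto x^k$.

	Let $k>1$. Put $V_{j,0}:=\int_j^{j+1}U$. For $h\ge1$, let $V_{j,h}$ be the
	integral of $u_t^I$ over $[j\,,j+1]$, where $I=(j-2^h\ell\,,j+1+2^h\ell)$.
	The $V_{j,h}$ increase with $h$, and \eqref{error} gives
	\[
		\|V_{j,h+1}-V_{j,h}\|_k\le\|M_j-V_{j,h}\|_k\le\e^{t\lambda(k)-4^h\Lambda^2/99}.
	\]
	In particular, $\Delta_\tau=\sum_{h\ge0}\sum_j(V_{j,h+1}-V_{j,h})$. For fixed $h$,
	the terms are independent when $j$ runs through one residue class modulo
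	$2^{h+2}\ell+1$. The inequality of von Bahr and Esseen \cite{vBE} states that
	$\E|\sum_j\zeta_j|^k\le2\sum_j\E|\zeta_j|^k$ for independent centered $\zeta_j$ and
	$1\le k\le2$. Applying it in each class, we obtain
	\[
		\|\Delta_\tau-\E\Delta_\tau\|_k\le4R^{1/k}\e^{t\lambda(k)}
		\sum_{h\ge0}(2^{h+2}\ell+1)\e^{-4^h\Lambda^2/99}.
	\]
	This suffices, since $\ell\le\e^\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stable}]
	The left side of \eqref{decomp} differs from $\int_0^{\tau R}u_t$ by at most the
	mass of $4\ell$ unit cells. By Lemma \ref{lem:upper} and \eqref{a}, that mass is
	$o(a)$ in $L^\alpha(\P)$. Hence it is $o(a)$ in probability, and in mean if
	$\alpha\ge1$. It is therefore enough to study the right side of \eqref{decomp}.

	Let $\nu(y):=n\P\{X>ay\}$ and $\nu'(y):=n\P\{Y_0>ay\}$. Theorem \ref{th:tail}
	and \eqref{seam} show that, as $t\to\infty$,
	\begin{equation}\label{nu}
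		\nu(y)\to y^{-\alpha}\quad\text{and}\quad\nu'(y)\to0\qquad(y>0).
	\end{equation}
	They show also that for each $\eta>0$, once $t$ is large,
	\begin{equation}\label{potter}
		\nu'(y)\le\nu(y)\le\max\left(y^{-\alpha-\eta},y^{-\alpha+\eta}\right)
		\qquad\text{for all }y>0.
	\end{equation}

	\emph{The case $\alpha<2$.} Let $g$ be continuous, with
	$|g(y)|\le\text{const}\cdot\min(y^{\alpha+2\eta},y^{\alpha-2\eta})$ for some small
	$\eta>0$. Then
	\begin{equation}\label{g}
		n\,\E g(X/a)\to\int_0^\infty g(y)\,\frac{\alpha\,\d y}{y^{1+\alpha}}
		\quad\text{and}\quad n\,\E g(Y_0/a)\to0.
	\end{equation}
	Indeed, \eqref{nu} handles compact subsets of $(0\,,\infty)$, and by \eqref{potter}
	the values in $(2^j,2^{j+1}]$ contribute $O(2^{-\eta|j|})$, uniformly in $j\in\Z$.

	We apply this to $g(y):=\e^{i\theta y}-1-i\theta\chi(y)$. Let
	$\mu:=\E\chi(X/a)$ and $\mu':=\E\chi(Y_0/a)$. Both vanish if $\alpha<1$. If
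	$1\le\alpha<2$, both are at most $\ell/a$ in absolute value, and
	\[
		n(\ell/a)^2\le t^C\e^{t(\alpha^3-3\alpha^2+1)/12}\to0.
	\]
	Since $\E\,\e^{i\theta X/a}=1+i\theta\mu+\E g(X/a)$, it follows from \eqref{g} that
	$\sum_{i<\lfloor\tau n\rfloor}(X_i/a-\mu)$ converges in law to $S_\alpha(\tau)$.
	The finite-dimensional distributions converge because the $X_i$ are i.i.d.
	In the same way, $\sum_{i<\lfloor\tau n\rfloor}(Y_i/a-\mu')\to0$ in probability.
	By \eqref{a} and Lemma \ref{lem:Delta} with $k=\alpha$,
	\[
		a^{-1}\left(\Delta_\tau-\1_{\{\alpha>1\}}\E\Delta_\tau\right)\to0
		\qquad\text{in probability.}
	\]
	This proves the theorem with $a_t:=a$. If $\alpha\le1$, the centering is
	$b_t:=na(\mu+\mu')$. If $\alpha>1$, every term of \eqref{decomp} has been centered
	at its mean, so that $b_t=R$.

	\emph{The case $\alpha\ge2$.} Define $a_t$ by
	\[
		a_t^2:=n\,\E(X\wedge a)^2=a^2\int_0^12y\,\nu(y)\,\d y.
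	\]
	By \eqref{nu} and Fatou's lemma, $a_t/a\to\infty$. Lemma \ref{lem:lower} and
	\eqref{error}, both with $k=2$, give
	$\P\{X>t^{-C}\e^{11t/24}\}\ge t^{-C}\e^{-2t/3}$, just as in the proof of
	\eqref{psi:rough}. Since $a\ge t^{-C}\e^{11t/24}$, we conclude that
	\[
		a_t^2\ge t^{-C}R\,\e^{t/4}.
	\]
	Hence $n\ell^2=o(a_t^2)$, and Lemma \ref{lem:Delta} with $k=2$ shows that
	$\|\Delta_\tau-\E\Delta_\tau\|_2=o(a_t)$.

	By \eqref{potter}, $n\,\E(X-a)_+$ and $n\,\E(Y_0-a)_+$ are $O(a)$. We may therefore
	replace $X_i$ and $Y_i$ by $X_i\wedge a$ and $Y_i\wedge a$. Because
	$\E X\le\ell$, the bound \eqref{seam} applies to every $z\ge2\ell$, and so
	\[
		n\,\E(Y_0\wedge a)^2\le4n\ell^2+2a_t^2/\Lambda=o(a_t^2).
	\]
	Thus the centered sum of the $Y_i\wedge a$ is negligible. Finally, the
	$X_i\wedge a$ are i.i.d., are bounded by $a=o(a_t)$, and satisfy
	$n\,\text{Var}(X\wedge a)\sim a_t^2$. Lindeberg's theorem gives the Brownian
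	limit. When $\alpha=2$ we have $a^2\le a_t^2\le n\,\E X^2\le t^Ca^2$ for large $t$,
	which is the stated estimate of $\log a_t$.
\end{proof}

\section{Proof of Theorem \ref{th:islands}}\label{sec:islands}

Here $\alpha<1$, and $S_\alpha$ is a subordinator. By Theorem \ref{th:stable}, the
distribution function of the measure $a^{-1}Ru_t(\tau R)\,\d\tau$ on $[0\,,1]$
converges to $S_\alpha$ in finite-dimensional distributions. Hence that measure
converges in law to $\d S_\alpha$. The jumps of $S_\alpha$, ranked and divided by
$S_\alpha(1)>0$, have the Poisson--Dirichlet $(\alpha\,,0)$ law \cite{PY}. Their
locations are i.i.d.\ uniform and independent of their sizes. This proves part 1.

For part 2 we show that two separated cells are unlikely both to be heavy.

\begin{lemma}\label{lem:two}
	If $t$ is large, $1\le w\le t/2$, and $|j-j'|\ge2w+1$, then
	\[
		\|M_j\wedge M_{j'}\|_\alpha\le t^C\e^{t\lambda(\alpha)-cw}.
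	\]
\end{lemma}

\begin{proof}
	The intervals $J:=(j-w\,,j+1+w)$ and $J':=(j'-w\,,j'+1+w)$ are disjoint. Let
	$L:=\int_j^{j+1}u_t^{J,w}$ and $L':=\int_{j'}^{j'+1}u_t^{J',w}$. Then
	\[
		M_j\wedge M_{j'}\le\sqrt{LL'}+(M_j-L)+(M_{j'}-L').
	\]
	By Lemmas \ref{lem:shear} and \ref{lem:upper}, each of the last two terms is at
	most $t^C\e^{t\lambda(\alpha)-w/98}$ in $\|\cdot\|_\alpha$.

	Let $\tilde u^J$ be the copy of $u_w^J$ that is built from the noise in
	$[t-w\,,t]\times J$. We claim that $u_t^{J,w}\le\tilde u^J\sup_Ju_{t-w}$ almost
	everywhere. To see this, apply the Markov property of $B$ at time $w$ in the
	approximation that defines $u_t^{J,w}$. The part of the path after time $w$
	contributes the $\epsilon$-approximation of $u_{t-w}(B_w)$. By \eqref{L2} and the
	independence of the noise before and after time $t-w$, we may replace it by
	$u_{t-w}(B_w)$ itself, with an error that vanishes in $L^2(\P)$. The claim follows
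	because $B_w\in J$.

	The same bound holds for $J'$. The fields $u_{t-w}$, $\tilde u^J$, and
	$\tilde u^{J'}$ are independent. Therefore, by Lemma \ref{lem:upper},
	\[
		\big\|\sqrt{LL'}\big\|_\alpha\le\Big\|\sup_{J\cup J'}u_{t-w}\Big\|_\alpha
		\Big\|\sup_{[0,1]}u_w\Big\|_{\alpha/2}
		\le t^C\e^{(t-w)\lambda(\alpha)+w\lambda(\alpha/2)}.
	\]
	It remains to note that $\lambda(\alpha)-\lambda(\alpha/2)=\alpha^2/32$.
\end{proof}

\begin{proof}[Proof of part 2]
	Take $w:=K'\log t$. By Lemma \ref{lem:two} and \eqref{a}, the probability that
	$M_j\wedge M_{j'}>a/\ell^2$ for some integers $j,j'\in[0\,,R]$ with
	$2w+1\le j'-j\le\ell$ is at most
	\[
		2\ell\left(\ell^2t^{C-cK'}\right)^\alpha.
	\]
	We fix $K'$ so large that this tends to zero. Off that event, each
	$A_i\subset[0\,,R]$ contains an interval of length at most $4w+3$, around its
	heaviest cell, which carries all but $a/\ell$ of $\int_{A_i}u_t$. In particular,
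	that interval has mass at least $X_i-a/\ell$.

	We saw in Section \ref{sec:stable} that
	$\int_0^Ru_t=\sum_{i<\lfloor n\rfloor}X_i+o(a)$ in probability, and that
	$a^{-1}\int_0^Ru_t$ has a strictly positive limit in law. Let $\delta\in(0\,,1)$.
	By \eqref{potter} with $\eta=(1-\alpha)/2$,
	\[
		n\,\E(X\,;X\le\delta a)\le a\int_0^\delta\nu(y)\,\d y\le Ca\,\delta^{(1-\alpha)/2}.
	\]
	So if $\delta$ is small and $t$ is large, then with probability at least
	$1-\epsilon/2$ the $X_i$ that exceed $\delta a$ make up a fraction at least
	$1-\epsilon/2$ of the mass. The expected number of these $X_i$ is at most
	$\nu(\delta)\to\delta^{-\alpha}$, so their number is tight. We select the short
	interval in each of the corresponding blocks, and take $K:=5K'$.
\end{proof}

\section{Proof of Theorem \ref{th:gumbel}}\label{sec:gumbel}

We return to general admissible $(t\,,R)$, and let $\Phi$ be the $L^\infty$ norm.
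Take $m$ from Theorem \ref{th:tail}, and take $U$, $X_i$, $Y_i$ from the beginning
of Section \ref{sec:stable}. All limits below are uniform over admissible
$(t\,,R)$.

For fixed $x\in\R$, Theorem \ref{th:tail} and \eqref{seam} give
\begin{equation}
	\frac R\ell\,\P\left\{\log X>m+\frac x\alpha\right\}\to\e^{-x},\qquad
	\frac R\ell\,\P\left\{\log Y_0>m+\frac x\alpha\right\}\to0.
\end{equation}
Hence, with probability tending to one, $U$ does not exceed any of the levels
$\e^{m+x_j/\alpha}$ on a short block that meets $[0\,,R]$, nor on a long block that
contains an endpoint of some $RT_j$. The interval $RT_j$ contains
$|T_j|R/\ell+O(1)$ whole long blocks, and the $X_i$ are independent. It follows that
\begin{equation}\label{gumbel:U}
	\P\left\{\Phi_{RT_j}(U)\le\e^{m+x_j/\alpha}\ \text{ for all }j\right\}
	\to\prod_{j}\exp\left(-|T_j|\e^{-x_j}\right).
\end{equation}

It remains to replace $U$ by $u_t$. By \eqref{error}, \eqref{legendre}, and a union
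bound over unit cells,
\[
	\P\left\{\Phi_{[0,R]}(u_t-U)>\e^{m-\Lambda^2/200}\right\}\le
	2\exp\left(-\alpha\left[\frac{\Lambda^2}{99}-\frac{\Lambda^2}{200}-C\Lambda\right]\right)\to0.
\]
Because $2\kappa\le\alpha\le\e^\Lambda$, for every fixed $x\in\R$ and $\eta>0$ we have
\[
	\e^{-\Lambda^2/200}\le\e^{x/\alpha}-\e^{(x-\eta)/\alpha}
\]
once $R$ is large. Recall also that $U\le u_t$ and that $u_t$ is continuous.
Up to $o(1)$, the probability in Theorem \ref{th:gumbel} therefore lies between
the left side of \eqref{gumbel:U} at $(x_j-\eta)_j$ and its value at $(x_j)_j$.
Let $R\to\infty$ and then $\eta\downarrow0$.\qed

\end{document}
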